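# Irreducibility of Spaces of Polynomials with Several Prescribed Critical Orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove that the polynomials of degree $d$ with at most $d-2$ marked periodic critical points of prescribed periods form an irreducible variety. This holds in every degree and for all periods, and the bound $d-2$ is sharp. More generally, we give a counting condition on a mapping schema under which its realizations form a smooth irreducible variety. The condition also applies to many schemata with several strictly preperiodic critical points.*

## 1. Introduction.

When some critical points of a polynomial have finite orbits, these orbits are recorded by a finite weighted graph, called a mapping schema. Poirier [Po] determined which schemata occur when all critical orbits are finite (see also [FKKPS]). Such a schema has only finitely many realizations. If some critical points are left unconstrained, the realizations form a variety of positive dimension, and one asks whether it is irreducible. Milnor [M, Question 5.3] raised this question for cubic polynomials with one periodic critical point. We study it in every degree and for any number of prescribed orbits.

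**1.1 Definition: Mapping Schemata.** Following [Po], a *schema* $S=(|S|,F,w)$ consists of a non-empty finite set $|S|$ of vertices, a map $F:|S|\to|S|$, and integer weights $w(a)\ge 0$. Put $\delta(a)=w(a)+1$ and $w(S)=\sum_a w(a)$.

A vertex is *critical* if its weight is positive. A cycle is *critical* if it contains a critical vertex, and $S$ is *hyperbolic* if all its cycles are critical. Two different vertices with the same image are *siblings*.

**1.2 Definition: Realizations.** Fix $d\ge 3$. Let $\mathcal P$ be the space of monic centered polynomials of degree $d$, and let $\mathcal C$ be the space of injective maps $x:|S|\to\mathbf C$. The *realization space* $X(S)$ is the set of $(f,x)\in\mathcal P\times\mathcal C$ such that, for every vertex $a$,
$$f(x_a)=x_{F(a)},\qquad f^{(j)}(x_a)=0\quad(1\le j\le w(a)).\tag{1}$$
Nothing is required of the remaining $r=d-1-w(S)$ critical points, which we call *spare*.

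The variety $X(S)$ is smooth of pure dimension $r$ (Appendix A). It is therefore irreducible if and only if it is non-empty and connected.

**Theorem A.** *Let $S$ be a disjoint union of critical cycles with $w(S)\le d-2$. Then $X(S)$ is irreducible.*

The periods and weights are arbitrary, and a cycle may contain several critical vertices. Theorem A is a case of a more general statement.

**1.3 Definition: Roomy Schemata.** For a vertex $b$ let $\deg(b)=\sum_{F(a)=b}\delta(a)$. A realizable schema satisfies $\deg(b)\le d$. We say that $S$ is *roomy* if

a) no two critical vertices are siblings;

b) $\deg(b)+\deg(b')\le d$ whenever $b\ne b'$;

c) $w(S)\le d-2$.

**Theorem B.** *If $S$ is hyperbolic and roomy, then $X(S)$ is irreducible.*

**Proof of Theorem A.** A union of cycles has no siblings, and $\deg(b)+\deg(b')\le w(S)+2\le d$. So Theorem B applies. #

**1.4 Caution.** Condition c) cannot be weakened. If $w(S)=d-1$ then $X(S)$ is finite, and usually has many points. For example, the critical point of $z^d+c$ has period two for $d-1$ values of $c$.

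Nor is c) enough by itself. Let $d=6$, and let $S$ consist of two fixed vertices and one sibling of each, all four of weight one. The curve $X(S)$ contains infinitely many even polynomials, namely the monic centered conjugates of $3u^2-2u^3$, where $u=z+\tau z(z-1)$ and $\tau$ is generic.

Now take a polynomial with monodromies $(12)(34)$, $(23)(45)$ and $(56)$. After an affine change of variable in the source, its first two critical values are fixed critical points, so it also gives a point of $X(S)$. Its monodromy group is transitive and contains a $5$-cycle, hence is primitive. This point is therefore not an even polynomial, and $X(S)$ is reducible.

**1.5 Definition: Criticalization.** Suppose that every non-critical cycle of $S$ contains a vertex without siblings. Choose one in each such cycle and raise its weight to one. The resulting hyperbolic schema $S^+$ is a *criticalization* of $S$. Note that $X(S^+)\subset X(S)$.

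**Theorem C.** *If $S$ has a roomy criticalization, then $X(S)$ is irreducible.*

Earlier results concern a single critical orbit. Arfeux and Kiwi [AK] answered Milnor's question, which is the case $d=3$ of Theorem A; our proof does not use theirs. A critical point which eventually maps to a fixed point was treated by Buff, Epstein and Koch [BEK] in degree three, and by Patra [Pa1] in odd prime degree. See [Pa2] for cubics with eventual period two, and [Ra, §1.2] for the general problem. Theorem A covers every codimension up to $d-2$, and so includes the higher degree analogues of Milnor's curves.

Our plan resembles that of [Po]: build a topological object with the required schema, and then convert it into a polynomial. Poirier's objects are Hubbard forests. These are rigid, whereas we need objects that vary in paths, so we use quasiregular maps instead. Section 6 uses two devices found in [Po]. One is making a vertex critical [Po, §6.9]. The other is the principle that a critical point must lie between two points with the same image [Po, Lemma 3.2].

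The comparison of parameter spaces with spaces of branched coverings is due to Rees [Re]. For quadratic rational maps it is delicate, because the associated deformation spaces can be disconnected [HK], [FKS]. Bartholdi [B] proved a connectedness theorem for bicritical branched coverings, analogous to our Proposition 3.5.

Section 2 states the consequences for moduli space. Section 3 reduces Theorem B to two propositions, which are proved in Sections 4 and 5. Section 6 deals with non-critical cycles, and Section 7 concludes. The appendices contain the proof of smoothness and the classical facts that we quote.

## 2. An Application to Parameter Space.

**2.1 Definition.** Fix $s$ triples $(w_i,k_i,n_i)$ with $w_i,n_i\ge1$ and $k_i\ge0$. Consider polynomials of degree $d$ with marked critical points $c_1,\dots,c_s$ whose orbits are pairwise disjoint. We require $c_i$ to have multiplicity at least $w_i$, exact preperiod $k_i$ and exact eventual period $n_i$. Let $\Sigma$ be the space of their affine conjugacy classes, and let $m$ be the number of indices with $k_i\ge1$.

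**2.2 Theorem.** *Suppose that $s\ge2$, that $n_i\ge2$ whenever $k_i\ge1$, and that*
$$w_1+\dots+w_s+m\le d-2.$$
*Then $\Sigma$ is irreducible, of dimension $d-1-\sum w_i$.*

**Proof.** We have $\Sigma=X(S)/(\mathbf Z/(d-1))$, where $S$ has one component $S_i$ for each orbit. If $k_i\ge1$, exactly one vertex of the cycle of $S_i$ has a sibling. Since $n_i\ge 2$, a criticalization $S^+$ exists. It satisfies a) and c).

For b), let $\omega_i$ be the weight of the $i$-th component of $S^+$, so that $\sum\omega_i\le d-2$. The positive values of $\deg(b)-1$ on this component are

- $w_i$, if $k_i=0$;
- $w_i+1$ and $1$, if $k_i=1$;
- $w_i$, $1$ and $1$, if $k_i\ge2$.

Each is at most $\omega_i$, and the sum of two of them is at most $\omega_i+1$. As $s\ge2$, condition b) follows. Now apply Theorem C. #

The same proof works for $s=1$ if $k_1\neq1$. We can also allow critical orbits to merge. An *end* of a schema is a vertex with no preimage.

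**2.3 Corollary.** *Let $S$ be hyperbolic with $w(S)\le d-2$. If every end is critical and no critical vertex has a sibling, then $X(S)$ is irreducible.*

**Proof.** It suffices to show that $(\deg(b)-1)+(\deg(b')-1)\le w(S)$ for $b\ne b'$. A positive term equals either $w(a)$, for a critical preimage $a$, or $j-1$, for a family of $j$ siblings.

The terms of the first kind add up to $w(S)$. Those of the second kind add up to the number of ends, which is at most $w(S)$. Finally, $j$ siblings give $j$ different critical vertices: an end above each non-periodic sibling, and a critical vertex on the cycle of a periodic one. Hence $w(a)+j-1\le w(S)$ for every critical $a$. #

**Remark.** For $m=0$ the bound in Theorem 2.2 is sharp. For $m>0$ we spend one spare critical point on each non-critical cycle, and we do not know whether this is necessary. The case $k_i\ge1$, $n_i=1$ is not covered.

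## 3. Strategy.

We first separate the source of a polynomial from its target.

**3.1 Definition.** Let $W$ be the variety of triples $(P,x,y)\in\mathcal P\times\mathcal C\times\mathcal C$ such that
$$P(x_a)=y_{F(a)},\qquad P^{(j)}(x_a)=0\quad(1\le j\le w(a)).$$
Thus $X(S)$ is the part of $W$ where $x=y$ (compare [HK]). If a homeomorphism $h$ carries $y$ to $x$, then $P\circ h$ realizes $S$ topologically.

**3.2 Definition: Models.** A *path of models* is a family $g_t=P_t\circ h_t$ with markings $y(t)$, for $0\le t\le1$, such that

i) the $h_t$ are diffeomorphisms of $\mathbf C$, depend continuously on $t$ in the $C^1$ topology, and equal the identity outside a fixed disk;

ii) for some $\rho>0$, each $h_t$ is a translation on the disk of radius $\rho$ about each $y_a(t)$;

iii) $t\mapsto(P_t,h_t(y(t)),y(t))$ is a path in $W$.

**3.3 Lemma.** *Let $(P_t,x(t),y(t))$ be a path in $W$, and let $\gamma_t$ be a continuous family of paths in $\mathcal C$ from $y(t)$ to $x(t)$. Then there is a path of models $P_t\circ h_t$ with markings $y(t)$, such that $h_t$ is the identity whenever $\gamma_t$ is constant.*

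**Proof.** Choose $\rho$ so that the points of every configuration $\gamma_t(\sigma)$ are more than $5\rho$ apart. Let $\beta$ be a smooth function equal to $1$ for $|z|\le\rho$ and to $0$ for $|z|\ge2\rho$. Write $p^i=\gamma_t(i/N)$. For $N$ large the maps
$$z\mapsto z+\sum_a\beta(z-p^i_a)\,(p^{i+1}_a-p^i_a),\qquad 0\le i<N,$$
are $C^1$ close to the identity, uniformly in $t$. Let $h_t$ be their composition. #

Theorem B rests on the next two statements.

**3.4 Proposition.** *Let $S$ be hyperbolic. For every path of models there is a path in $X(S)$ which coincides with $(P_t,y(t))$ at all times $t$ for which $h_t$ is the identity.*

This is a version with parameters of the Levy–Berstein Theorem [H, Theorem 10.3.9]. The orbits of the spare critical points are arbitrary and may change with $t$.

**3.5 Proposition.** *Let $S$ be roomy. Then $W$ is non-empty and path connected. For any base point of $W$, every element of $\pi_1(\mathcal C)$ is the $y$-projection of a loop in $W$ whose $x$-projection is null-homotopic.*

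## 4. Relaxing a Path of Models.

*We prove Proposition 3.4 by alternating two operations. The first is Thurston's pull-back [DH], with all maps kept conformal near the marked points as in [CT] and [ZJ]. It enlarges the region of conformality. The second uses the room so gained to reduce the dilatation by a definite factor.*

We omit $t$ from the notation. The letters $C,c$ denote positive constants, independent of $t$ and of the quantities $n,\eta$ introduced below. The notation $h^\mu$ and the facts (Q0)–(Q3) are in Appendix B.

**4.1 Traps.** Let $\ell(a)$ be the least $\ell\ge0$ such that $F^{\circ\ell}(a)$ is critical. It exists because $S$ is hyperbolic. There is $C_0\geq1$ with
$$|g(z)-y_{F(a)}|\le C_0|z-y_a|^{\delta(a)}\qquad\text{for } |z-y_a|\le\rho .$$
Put $r_a=\varepsilon(2C_0)^{-\ell(a)}$. For small $\varepsilon<\rho$ we have $C_0r_a^{\delta(a)}\le r_{F(a)}/2$ for all $a$. Indeed, equality holds if $a$ is not critical, and otherwise the left side is $O(\varepsilon^2)$.

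Let $U_a$ be the open disk of radius $r_a$ about $y_a$, and let $U_\infty=\{|z|>R\}$. Choose $\varepsilon$ small and $R$ large, so that these sets are disjoint, and so that $h$ is the identity and $|g|>2R$ on $U_\infty$. Call their union $U$. Then $h$ is conformal on $U$, and $g(U)$ is contained in
$$U'=\bigcup_a\{|z-y_a|\le r_a/2\}\cup\{|z|\ge2R\}.$$
Define $U''$ in the same way with radii $3r_a/4$ and $3R/2$. Using fixed radial profiles, choose a smooth function $\chi:\mathbf C\to[0,1]$ which equals $1$ on $U'$ and is supported in $U''$.

**4.2 The Induction.** Start with $P_0=P$ and $h_0=h=h^{\mu_0}$. (From now on subscripts count steps.) Choose $\kappa_0\in(0,1)$ with $\|\mu_0\|_\infty\le\kappa_0$ for all $t$. Put $\kappa_n=(1-\eta)^n\kappa_0$, where $\eta\in(0,1/2]$ will be fixed in §4.4.

We construct $P_n\in\mathcal P$ and $h_n=h^{\mu_n}$, with $P_n$ and $\mu_n\in L^1$ continuous in $t$. Writing $\phi_0=\mathrm{id}$ and $\phi_{n+1}=h_n\circ\phi_n$, we require that

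(I1) $\phi_{n+1}$ is conformal on $U$;

(I2) $P_n\circ\phi_{n+1}=\phi_n\circ g$ on $U$;

(I3) $\|\mu_n\|_\infty\le\kappa_n$.

These hold for $n=0$. Suppose that they hold up to step $n$.

**4.3 Lemma.** *The coefficient $\mu_n$ vanishes on $\phi_n(U)$, and this set contains $\{|z|>2R\}$. The polynomial $P_n$ lies in a fixed compact subset of $\mathcal P$. For $z\in U''$ we have $|\phi_n'(z)|\ge c$, and $\phi_n(U)$ contains the disk of radius $c$ about $\phi_n(z)$.*

**Proof.** The first sentence follows from (I1) and (Q0). By (Q0), $\phi_n$ and $\phi_{n+1}$ move points by at most $3R$. Each point of the circle $|z|=3R$ is therefore $\phi_{n+1}(\zeta)$ with $R<|\zeta|\le6R$. So (I2) bounds $P_n$ on that circle, which proves the second sentence.

Put $s_a^i=|\phi_i'(y_a)|$, and let $i<n$. On $U_a$ the map $g$ is a monic polynomial. Hence there is $\zeta$ with $|\zeta-y_a|=r_a/2$ and $|g(\zeta)-y_{F(a)}|\ge(r_a/2)^d$. Koebe's theorem gives
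$$|\phi_i(g(\zeta))-\phi_i(y_{F(a)})|\ge c\,s^i_{F(a)},\qquad |\phi_{i+1}(\zeta)-\phi_{i+1}(y_a)|\le2r_a\,s_a^{i+1}.$$
By (I2), $P_i$ has local degree at least $\delta(a)$ at $\phi_{i+1}(y_a)$. Its coefficients are bounded, and $\phi_{i+1}(U_a)\subset\{|z|\le 2R\}$. Thus, for a constant $C_1\ge1$,
$$s^i_{F(a)}\le C_1\,(s_a^{i+1})^{\delta(a)}.\tag{2}$$

Let $N$ be the number of vertices, so that $\ell(a)<N$. We claim that
$$s_a^i\ge C_1^{-N-\ell(a)}\qquad(i\le n).$$
This is clear for $i=0$. Assume it for $i$. If $a$ is not critical, then $\ell(F(a))=\ell(a)-1$, and (2) gives the claim for $i+1$. If $a$ is critical, (2) gives $(s_a^{i+1})^{\delta(a)}\ge C_1^{-2N}$. Since $\delta(a)\ge2$, we get $s_a^{i+1}\ge C_1^{-N}$, as required.

The last sentence of the lemma now follows from Koebe's theorems on each $U_a$. On $U_\infty$ it follows from the same theorems and the normalization $\phi_n(z)=z+O(1/z)$. #

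**4.4 The Inductive Step.** Choose a constant $R_1$ with $|P_n(z)|>5R$ for $|z|\ge R_1$. The pull-back $\nu=P_n^*\mu_n$ is supported in $|z|\le R_1$. It has norm at most $\kappa_n$ and vanishes on $P_n^{-1}(\phi_n(U))$. Put
$$u=h^{\nu},\qquad \tilde u=h^{(1-\eta)\nu},\qquad P_{n+1}=h_n\circ P_n\circ u^{-1}.$$
The map $P_{n+1}$ is holomorphic and equals $z^d+O(z^{d-2})$ at infinity, so it belongs to $\mathcal P$.

Let $\chi_n=\chi\circ\phi_n^{-1}\circ P_n$. This smooth function equals $1$ for $|z|\ge R_1$. By (I2) it also equals $1$ on $\phi_{n+1}(U)$. Lemma 4.3 shows that $|\nabla\chi_n|\le C$, and that $\nu$ vanishes on a disk of fixed radius about each point of the support of $\chi_n$. Define
$$h_{n+1}=\tilde u+\chi_n\,(u-\tilde u).$$

Off the support of $\chi_n$, this map has Beltrami coefficient $(1-\eta)\nu$. On the support, $u$ and $\tilde u$ are conformal. There (Q2), Cauchy's estimate and (Q3) give
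$$|u-\tilde u|+|u'-\tilde u'|\le C\eta\kappa_n,\qquad |u'|\ge c_2.$$
Moreover,
$$\bar\partial h_{n+1}=(u-\tilde u)\,\bar\partial\chi_n,\qquad \partial h_{n+1}=u'-(1-\chi_n)(u'-\tilde u')+(u-\tilde u)\,\partial\chi_n .$$
Hence $|\bar\partial h_{n+1}|\le C_2\eta\kappa_n$ and $|\partial h_{n+1}|\ge c_2-C_2\eta$ on the support.

The constants $c_2,C_2$ do not depend on $n$, $t$ or $\eta$. Fix $\eta$ once and for all so that $C_2\eta\le c_2/3$. Then the Beltrami coefficient $\mu_{n+1}$ of $h_{n+1}$ is at most $\kappa_n/2$ in modulus on the support. This proves (I3).

It follows that $h_{n+1}=G\circ h^{\mu_{n+1}}$ with $G$ entire. Near infinity $h_{n+1}=u$, so $G(z)=z+O(1/z)$ and $G$ is the identity. Thus $h_{n+1}=h^{\mu_{n+1}}$.

On $\phi_{n+1}(U)$ we have $h_{n+1}=u$, and $u$ is conformal there. This proves (I1). For (I2), note that on $U$
$$P_{n+1}\circ\phi_{n+2}=P_{n+1}\circ u\circ\phi_{n+1}=h_n\circ P_n\circ\phi_{n+1}=\phi_{n+1}\circ g .$$

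It remains to check continuity in $t$. The coefficient $\nu$ is continuous in $L^1$: it is bounded, and away from small disks about the critical points the pull-back is a change of variables with bounded Jacobians. By (Q1), $u$, $\tilde u$ and $P_{n+1}$ are continuous in $t$. Finally, $\mu_{n+1}-(1-\eta)\nu$ equals $\bar\partial h_{n+1}/\partial h_{n+1}$ on the support of $\chi_n$ and vanishes elsewhere. By the formulas above it is continuous in $(t,z)$. The induction is complete.

**4.5 Proof of Proposition 3.4.** By (Q2), the maps $h_n$ and $u$ of step $n$ move points by at most $C\kappa_n$. The $P_n$ lie in a compact set and $\sum\kappa_n<\infty$. Therefore $P_n$ converges to some $f\in\mathcal P$, and $\phi_n(y_a)$ to some $x_a$, uniformly in $t$.

The disjoint sets $\phi_n(U_a)$ contain disks of fixed radius about the points $\phi_n(y_a)$. So $x$ is injective. Passing to the limit in (I2) gives (1). Thus $(f,x)$ is a path in $X(S)$.

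If $h$ is the identity at some time, then all $\mu_n$ vanish at that time, and $(f,x)=(P,y)$. #

## 5. The Spare Critical Point.

*In this section $S$ is roomy, and nothing is iterated. We prove Proposition 3.5 by moving a single spare critical point.*

Let $\mathcal H$ be the space of $P\in\mathcal P$ with distinct labelled critical points as follows. There is a point $x_a$ of multiplicity $w(a)$ for each critical vertex $a$, and there are $r\ge1$ simple spare points.

Let $V$ be the set of $(P,y)\in\mathcal H\times\mathcal C$ such that $P(x_a)=y_{F(a)}$ for critical $a$, and such that the spare critical values differ from each other and from all the $y_b$.

By condition a), the equations $P(x_a)=y_{F(a)}$ merely define some of the coordinates of $y$. A polynomial is determined by its critical points and its constant term. So $V$ is a Zariski open subset of an affine space. It is non-empty by (P2), and hence connected. By (P1), it is a covering of the space of configurations formed by $y$ and the spare critical values.

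A *placement* over $(P,y)\in V$ assigns to the non-critical vertices $a$ distinct simple preimages $x_a$ of the points $y_{F(a)}$. Placements exist because $\deg(b)\le d$. They form a finite covering $\widetilde V\to V$, and $\widetilde V$ maps naturally to $W$.

The image of $\widetilde V$ is dense in $W$. Indeed, given a point of $W$, perturb the critical points and the unconstrained coordinates of $y$ to obtain a point of $V$. Each non-critical $x_a$ can then be moved to a nearby preimage of the new $y_{F(a)}$.

**5.1 Lemma.** *The projection $y:V\to\mathcal C$ is surjective on fundamental groups.*

**Proof.** Let $I$ consist of $|S|$ and $r-1$ further indices. Assign the exponent $e_b=w(a)$ if $b$ is the image of a critical vertex $a$, and $e_b=0$ to the other vertices. The further indices have exponent $1$. For distinct points $(\xi_i)_{i\in I}$ put
$$\Pi(z)=\prod_{i\in I}(z-\xi_i)^{e_i},\qquad P_c(z)=d\int_0^z(\zeta-c)\,\Pi(\zeta)\,d\zeta,\qquad y_i(c)=P_c(\xi_i).$$
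Here $\Pi$ has degree $d-2$. Each $y_i(c)$ is affine in $c$, while $P_c(c)$ has degree $d$ in $c$. Moreover, $y_i(c)=y_j(c)$ exactly when $c$ equals
$$c_{ij}=\int_{\xi_i}^{\xi_j}\zeta\,\Pi(\zeta)\,d\zeta\ \Big/\int_{\xi_i}^{\xi_j}\Pi(\zeta)\,d\zeta .$$

Let $\xi_j\to\xi_i$ with the other points fixed. The argument of $\Pi$ is then almost constant on the segment $[\xi_i,\xi_j]$. So the denominator is non-zero and $c_{ij}\to\xi_i$.

The rational functions $c_{ij}(\xi)$ are different for different pairs. To see this, take a second pair $\{k,l\}$ with $l\notin\{i,j\}$. Consider the point where $\xi_l=1$ and all other coordinates vanish. There $c_{kl}$ is continuous, with value in $(0,1)$. But $c_{ij}$ tends to $0$ along a suitable sequence converging to that point.

For generic $\xi$, therefore, the line $c\mapsto(y_i(c))$ meets the hyperplanes $y_i=y_j$ once each, at distinct points. By (P3), its loops generate $\pi_1(\mathcal C)$. After centering $P_c$ by a translation of the source, all but finitely many $c$ give points of $V$. The loops can be chosen to avoid the exceptional values. #

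**5.2 Lemma.** *There is a point of $V$ at which the loops with constant $y$ act transitively on placements.*

**Proof.** Take $P=P_c$ as above with $c$ large, and let $v=P(c)$. As $c\to\infty$, the polynomial $-P_c/c$ converges to one of degree $d-1$. So there is a closed round disk $\Delta$, containing all the $y_i$ in its interior, whose preimage has two components $\Delta_0$ and $\Delta_1$, of degrees $d-1$ and $1$. The first contains every critical point except $c$, and $v\notin\Delta$. We move only $v$, using (P1).

The radial segment from $v$ to $\partial\Delta$ has two lifts starting at $c$. One ends on $\partial\Delta_0$ and the other on $\partial\Delta_1$. When $v$ turns around $\Delta$, the covering over $\Delta$ does not change. In $d-1$ turns, the endpoint of the first lift runs over all of $\partial\Delta_0$.

Fix a vertex $b$. Let $p_1$ be the preimage of $y_b$ in $\Delta_1$, and let $p_0$ be any simple preimage in $\Delta_0$. Join $y_b$ to $\partial\Delta$ by an arc avoiding the other $y_i$. Turn $v$ until the lift of the radial segment meets the lift of this arc which starts at $p_0$. Then slide $v$ along the segment and the arc into a small disk $D$ about $y_b$.

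The component of $P^{-1}(D)$ containing $c$ is now a double cover of $D$, branched only at $c$, and it contains the continuations of $p_0$ and $p_1$. Varying its branch value gives a family in $\mathcal H$ parametrized by all $v\in D$. Hence one turn of $v$ around $y_b$ is a closed loop in $V$. The local model $z^2+v$ shows that this loop exchanges $p_0$ and $p_1$. It fixes every other preimage of every $y_i$.

Return $v$ along the path by which it came. We have realized the transposition $(p_0\,p_1)$. For each $b$, these transpositions generate all permutations of the simple preimages of $y_b$. #

**5.3 Lemma.** *Let $b\ne b'$. There is a loop in $W$ whose $x$-projection is null-homotopic and whose $y$-projection is a meridian of the hyperplane $y_b=y_{b'}$.*

**Proof.** Choose $y^0$ whose only coincidence is $y^0_b=y^0_{b'}$. By (P2) and condition b), there is $P\in\mathcal H$ with $P(x_a)=y^0_{F(a)}$ for critical $a$, and with distinct spare critical values away from $y^0$. Condition b) also leaves enough simple preimages to place the non-critical vertices at distinct points.

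By (P1), this $P$ and this injective $x$ extend continuously to all $y$ near $y^0$. Let $y$ run over a small meridian. Then $x$ stays in a small ball in $\mathcal C$. #

**5.4 Proof of Proposition 3.5.** By Lemma 5.2, $\widetilde V$ is connected. Its image is dense in $W$, so the variety $W$ is connected, and hence path connected.

At the base point of Lemma 5.2, a loop in $V$ lifts to a path in $\widetilde V$. This path can be closed up without moving $y$. By Lemma 5.1, $y_*:\pi_1(W)\to\pi_1(\mathcal C)$ is therefore onto.

It follows that $y_*(\ker x_*)$ is a normal subgroup of $\pi_1(\mathcal C)$. By Lemma 5.3 it contains a meridian of each hyperplane. Such meridians normally generate $\pi_1(\mathcal C)$, so this subgroup is the whole group. #

## 6. Non-critical Cycles.

*In this section $S$ is not hyperbolic and has a roomy criticalization $S^+$. We show that every component $Z$ of $X(S)$ meets $X(S^+)$.*

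List the criticalized vertices as $a_1,\dots,a_r$, with repetitions, so that each occurs at least once. This is possible because $w(S^+)\le d-2$. These vertices are periodic and have no siblings.

Let $\overline Z$ be the closure of $Z$ in $\mathcal P\times\mathbf C^{|S|}$. On $\overline Z$ we can write
$$f'(z)=d\,H(z)\prod_a(z-x_a)^{w(a)},$$
with $H$ monic of degree $r$.

**6.1 Lemma.** *At some point of $\overline Z$ we have $H(z)=\prod_i(z-x_{a_i})$.*

**Proof.** Let $\Phi:\overline Z\to\mathbf C^r$ record the coefficients of $H-\prod_i(z-x_{a_i})$. It suffices to show that $\Phi$ is proper. For then it is a finite morphism, and it is onto because $\dim\overline Z=r$.

We rescale, as in the study of infinity in [BH]. Suppose that a sequence diverges in $\overline Z$ while $\Phi$ stays bounded. Let $M$ be the largest modulus of the $x_a$ and the roots of $H$. Bounds on these points bound $f$, so $M\to\infty$.

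Replace $f(z)$ by $M^{-d}f(Mz)$ and $x$ by $x/M$, and pass to a limit $(\tilde f,\tilde x)$. Equation (1) gives $\tilde f(\tilde x_a)=0$ for all $a$. Since $\Phi$ is bounded, every critical point of $\tilde f$ is one of the $\tilde x_a$. Thus $0$ is the only critical value of $\tilde f$, and $\tilde f=z^d$.

All the rescaled points therefore tend to $0$. This contradicts the choice of $M$. #

**6.2 Lemma.** *At such a point $(f,x)$ the map $x$ is injective. Hence $(f,x)\in Z\cap X(S^+)$.*

**Proof.** Let $(f_n,x^n)\in Z$ converge to $(f,x)$. We pass to subsequences freely. Every marked cycle of $f$ contains a critical point.

**Step 1: Periodic vertices do not collide with each other.** Otherwise two different fixed points of an iterate of $f_n$ would converge to one fixed point of the same iterate of $f$. Its multiplier would be $1$, whereas it is $0$.

**Step 2: Periodic vertices do not collide with non-periodic ones.** Let $E$ be the set of pairs $(a,b)$ with $a$ non-periodic, $b$ periodic and $x_a=x_b$. Suppose that $E\ne\emptyset$.

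For periodic $b$, let $\ell(b)$ be the number of steps from $x_b$ to the first critical point of $f$ on its cycle. Fix $L>\max_a|f'(x_a)|$, and put
$$\rho_n(a,b)=L^{\ell(b)}\,|x^n_a-x^n_b|.$$
For $(a,b)\in E$ and large $n$ we have $\rho_n(F(a),F(b))<\rho_n(a,b)$. If $f'(x_b)=0$, the ratio of the two sides tends to zero.

We may assume that one pair $(a,b)$ minimizes $\rho_n$ on $E$ for all $n$. Then $(F(a),F(b))\notin E$, so $F(a)$ is periodic. By Step 1, $a$ and $b$ are siblings. In particular $b$ is not one of the $a_i$, and Step 1 gives $H(x_b)\ne0$.

We need the following observation. If $e$ is a sibling of $b$ with $x_e=x_b$, then some critical vertex $e'\notin\{e,b\}$ of $S$ satisfies
$$|x^n_{e'}-x^n_b|=O(|x^n_e-x^n_b|).$$
Otherwise, on the segment $[x^n_b,x^n_e]$ we would have
$$f_n'(z)=K_n(1+o(1))\,(z-x^n_b)^{w(b)}(z-x^n_e)^{w(e)},\qquad K_n\neq0 .$$
The last product has constant argument on the segment. So the integral of $f_n'$ would not vanish, contrary to $f_n(x^n_e)=f_n(x^n_b)$.

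Apply the observation to $e=a$. If the critical vertex obtained is again a sibling of $b$, apply it once more to that vertex. By condition a), we arrive at a critical vertex $e'$ with
$$F(e')\ne F(b),\qquad |x^n_{e'}-x^n_b|=O(\rho_n(a,b)).$$
Then $x_{e'}=x_b$, so $f'(x_b)=0$. By Step 1, $(F(e'),F(b))\in E$. But $\rho_n(F(e'),F(b))=o(\rho_n(a,b))$, which contradicts minimality.

**Step 3: There are no other collisions.** Call a non-empty fibre of $x$ a *cluster*. Every vertex eventually maps to a periodic one, whose cluster is a singleton. So if $x$ is not injective, some cluster $K$ with at least two vertices maps into a singleton cluster.

The vertices of $K$ are siblings, so the local degree of $f$ at their common position is at least $\sum_{a\in K}\delta(a)$. They are not periodic, so none is an $a_i$. The local degree is therefore exactly $1+\sum_{a\in K}w(a)$, which is smaller. This is a contradiction. #

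## 7. Coda.

**Proof of Theorem B.** Take a point $(P,x,y)\in W$ and a path from $y$ to $x$ in $\mathcal C$. Lemma 3.3 and Proposition 3.4, applied to this constant family, show that $X(S)$ is non-empty.

Now take two points of $X(S)$, and join them by a path in $W$. Its $x$- and $y$-projections have the same endpoints. By Proposition 3.5 we can precede the path by a loop so that the two projections become homotopic relative to their endpoints.

The homotopy is a family of paths $\gamma_t$ from $y(t)$ to $x(t)$, with $\gamma_0$ and $\gamma_1$ constant. Lemma 3.3 turns it into a path of models whose diffeomorphisms at both ends are the identity. Proposition 3.4 then gives a path in $X(S)$ between the two points. So $X(S)$ is connected, and it is irreducible by Lemma A.1. #

**Proof of Theorem C.** We may assume that $S$ is not hyperbolic. By Theorem B, $X(S^+)$ is a non-empty connected subset of $X(S)$. By Lemma 6.2 it meets every component. So the smooth variety $X(S)$ is connected. #

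## Appendix A: Smoothness.

The next lemma is a standard case of the transversality of Thurston and Epstein. We include the proof, which follows the method of [BT].

**A.1 Lemma.** *The equations (1) have independent differentials at every point of $X(S)$. Hence $X(S)$ is smooth of pure dimension $d-1-w(S)$.*

**Proof.** Consider a linear relation, with coefficient $\lambda_{a,0}$ for the equation $f(x_a)-x_{F(a)}=0$ and $\lambda_{a,j}$ for $f^{(j)}(x_a)=0$. Put
$$\omega(z)=\sum_a\sum_{j=0}^{w(a)}\frac{j!\,\lambda_{a,j}}{(z-x_a)^{j+1}},\qquad q=\omega f'.$$
Varying $f$ shows that the finite residues of $\omega p$ add up to zero for every polynomial $p$ of degree at most $d-2$. So $\omega=O(z^{-d})$ and $q=O(1/z)$ at infinity.

The poles of $q$ are simple. Varying $x_a$ shows that its residue at $x_a$ is $\sum_{F(b)=a}\lambda_{b,0}$. The residue theorem for $\omega(z)/(f(z)-y)$ now gives
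$$\sum_{f(z)=y}\frac{q(z)}{f'(z)^2}=\sum_b\frac{\lambda_{b,0}}{y-x_{F(b)}}=q(y).$$

It follows that $\int_D|q|\le\int_{f^{-1}(D)}|q|$ for every disk $D$. If $D$ is a large disk about the origin, $f^{-1}(D)$ is compactly contained in $D$. So $q=0$, and all $\lambda_{a,j}$ vanish. #

## Appendix B: Classical Facts.

**B.1 Quasiconformal Maps** (see [Ah]). Let $\mu$ be supported in $|z|\le R'$, with $\|\mu\|_\infty<1$. There is a unique quasiconformal homeomorphism $h^\mu$ of $\mathbf C$ with Beltrami coefficient $\mu$ and $h^\mu(z)=z+O(1/z)$. It depends holomorphically on $\mu$.

(Q0) The map $h^\mu$ sends $\{|z|\le R'\}$ into $\{|z|\le2R'\}$, and $|h^\mu(z)-z|\le3R'$ everywhere. This follows from the area theorem and the maximum principle.

Now fix $R'$ and $\kappa_0<1$, and suppose that $\|\mu\|_\infty\le\kappa\le\kappa_0$.

(Q1) The maps $h^\mu$ form a compact family for uniform convergence, and $h^\mu$ depends continuously on $\mu\in L^1$.

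(Q2) We have $|h^{s\mu}-h^{s'\mu}|\le 3R'\kappa\,|s-s'|/(1-\kappa_0)$ for $s,s'\in[0,1]$. This is Cauchy's estimate for $\lambda\mapsto h^{\lambda\mu/\kappa}(z)-z$ on the unit disk.

(Q3) If $\mu$ vanishes on the disk of radius $\rho$ about $z$, then $|(h^\mu)'(z)|\ge c(R',\kappa_0,\rho)>0$. For bounded $z$ this follows from (Q1). For large $z$ it follows from (Q0) and Cauchy's estimate.

**B.2 Polynomials and Configurations.**

(P1) Consider monic centered polynomials of degree $d$ with $k$ distinct labelled critical points, of prescribed multiplicities adding up to $d-1$. The critical values define a local biholomorphism from this space to $\mathbf C^k$. It is a finite covering over the configurations of distinct points. Indeed, a tangent vector in the kernel is a polynomial of degree at most $d-2$ divisible by $P'$, so it vanishes. Also, bounded critical values force bounded coefficients.

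(P2) Suppose that distinct points of $\mathbf C$ are given, each with a partition of $d$. If the numbers $e-1$, taken over all parts $e$, add up to $d-1$, then some polynomial of degree $d$ has exactly these local degrees over these points. This is due to Thom; see [EKS, Proposition 5.2].

(P3) Suppose that a complex line meets each hyperplane of a finite arrangement in $\mathbf C^k$ in exactly one point, and that these points are distinct. Then the fundamental group of the punctured line maps onto that of the complement of the arrangement. This is Zariski's theorem; see [Di, Chapter 4].
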